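\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}

\begin{document}

\title[Webs of maximal rank and iterated integrals]{Planar webs of maximal rank come from iterated integrals of algebraic differentials}
\author{Claude}
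\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of \textsc{Lie}, a planar $4$-web of maximal rank comes from the abelian integrals of a plane quartic. For $d\geq5$ there are $d$-webs of maximal rank which do not come from a plane curve. We prove that every germ of planar $d$-web of maximal rank nevertheless has an algebraic origin. Near a generic point, it is cut out by $d$ algebraic fibrations on a level surface of iterated integrals of algebraic $1$-forms, of length at most $d-2$, and its abelian relations are restrictions of identities between rational functions. The same holds as soon as the rank exceeds $\frac12(d-2)(d-3)+1$, and this bound is sharp. As an application, we show that a $d$-web of maximal rank containing a $(d-1)$-web of rank zero is equivalent to a web of fibrations on a projective surface, and that its abelian relations are relations between abelian integrals.
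\end{abstract}

\maketitle

\section*{Introduction}

Let $u_1,\ldots,u_d$ be holomorphic functions on $(\C^2,0)$ with pairwise independent differentials. Their level curves form a $d$-web $\W=\W(u_1,\ldots,u_d)$. An {\sl abelian relation} of $\W$ is a functional equation
\[
f_1(u_1)+\cdots+f_d(u_d)=0 .
\]
The {\sl rank} $\rk\W$ is the number of independent abelian relations, modulo constants. \textsc{Bol} proved that it is at most $\pi_d=\frac12(d-1)(d-2)$. By \textsc{Abel}'s theorem, the web dual to a reduced plane curve of degree $d$ attains this bound, the $f_i$ being abelian integrals. \textsc{Lie}'s theorem on double translation surfaces says that for $d=4$ there is no other example, \emph{see}~\cite{BB38,PP15}.

For $d\geq5$ there are other examples, called {\sl exceptional}. The first, due to \textsc{Bol}, carries the five-term relation of the dilogarithm. Others involve the trilogarithm \cite{Pir05} or theta functions \cite{PT05}, and some exist for every $d\geq5$ \cite{MPP06}. \textsc{Chern} and \textsc{Griffiths} \cite{CG81} regarded the determination of exceptional webs as the fundamental problem of the subject, and \textsc{Griffiths} \cite{Gri04} drew attention to their apparent link with polylogarithms, \emph{cf.}~\cite{Pir21}.

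Work on this problem has mostly started from webs of a prescribed shape, usually global webs on a compact surface. A web of maximal rank is flat, and flatness can then be tested along the discriminant. This is the method of \textsc{Pereira}--\textsc{Pirio} \cite{PP10} and \textsc{Mar\'in}--\textsc{Pereira} \cite{MP13}, recently developed along invariant curves by \textsc{Bedrouni} \cite{Bed26}. But a germ of web is given by arbitrary holomorphic functions. In this paper we address the prior question: does maximality of the rank force any algebraic origin, that is, what remains of \textsc{Lie}'s theorem for $d\geq5$?

The answer is that abelian integrals must be replaced by iterated integrals. We call a foliation on an algebraic variety {\sl nilpotent of class $\leq c$} if it is defined by algebraic $1$-forms satisfying the \textsc{Maurer}--\textsc{Cartan} equations of a nilpotent \textsc{Lie} algebra of class $\leq c$. Its leaves are level sets of iterated integrals of length $\leq c$ of these forms (\S\ref{subsec:nilpotent}). Our main result is the following (Theorem~\ref{thm:main}).

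\medskip
\noindent{\sl Let $\W$ be a $d$-web on $(\C^2,0)$, $d\geq4$, of maximal rank, or more generally of rank at least $\pi_{d-1}+2$. There exist algebraic varieties $Y_1,\ldots,Y_d$, each with a nilpotent foliation by curves of class $\leq d-2$, and a subvariety $Y\subset Y_1\times\cdots\times Y_d$ on which these induce a nilpotent foliation by surfaces, with the following property. Near a generic point, $\W$ is equivalent to the web cut out on a leaf by the $d$ projections, and each abelian relation of $\W$ is the restriction of an identity $\rho_1+\cdots+\rho_d=0$ on $Y$, where $\rho_i$ is a regular function on $Y_i$.}
\medskip

Plane curves give models of class $1$, and \textsc{Bol}'s web has a model of class $2$. The bound $\pi_{d-1}+2$ is sharp for every $d$ (Example~\ref{eg:sharp}); for $d=4$ it is the hypothesis of \textsc{Lie}'s theorem. The conclusion restricts the special functions which can occur. For instance, the \textsc{Airy} function and the error function are excluded, although the latter is Liouvillian (Corollary~\ref{cor:linear}).

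We use the rank only to show that $\W$ is {\sl semi-extremal} (Definition~\ref{defin:semi}). This is the planar case of the hypothesis under which \textsc{Tr\'epreau} \cite{Tre06}, after \textsc{Bol} and \textsc{Chern}--\textsc{Griffiths}, proved the algebraization theorem in dimension $\geq3$. Our result is thus a substitute for that theorem in the dimension where it fails.

When the web is given, its abelian relations solve a linear differential system. Their nature was studied by \textsc{Pirio} \cite{Pir05} for webs with rational first integrals, and their Liouvillian character is the subject of recent work of \textsc{Fazoli} and \textsc{Pereira} \cite{FP26}. Without a hypothesis on the rank, such statements are necessarily relative to the functions defining the web. Here the web is unknown too, and the conclusion is relative to algebraic functions.

The proof has three steps. First, the functions $f_i$ satisfy algebraic differential equations (Proposition~\ref{pro:fg}). Next, the equations attached to the $i$-th foliation have a transverse \textsc{Lie} algebra. These $d$ algebras are pairwise independent, while the part of each one which acts on the $f_i$ is determined by the others (Lemmas~\ref{lem:saturation} and~\ref{lem:essential}). Finally, a commutator argument shows that this part is nilpotent (Lemma~\ref{lem:goursat}). The transverse algebras are an elementary form of \textsc{Malgrange}'s \textsc{Galois} groupoid \cite{Mal01}, and we handle them with \textsc{K\"ahler} differentials in the manner of \textsc{Ax} \cite{Ax71}. The commutator argument is familiar for subdirect products of groups, \emph{cf.}~\cite{BM09}.

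As an application, we prove an algebraicity theorem (Theorem~\ref{thm:algebraic}): {\sl if $d\geq5$, if $\W$ has maximal rank and if one of its $(d-1)$-subwebs has rank zero, then $\W$ is equivalent to a web of fibrations on a projective surface, and the $f_i$ are abelian integrals.} We do not classify exceptional webs, and we do not know whether every web of maximal rank is equivalent to a global web on a projective surface. This is false in the full range of the main theorem (Example~\ref{eg:transcendental}).

%=====================================================================

\section{Preliminaries}

\subsection{Webs and abelian relations}\label{subsec:webs}

Let $\W=\W(u_1,\ldots,u_d)$, with $d\geq4$. We denote by $\A(\W)$ the space of its abelian relations $f=(f_1,\ldots,f_d)$, modulo the constant ones. We work on a small connected neighborhood $U$ of $0$ on which the $u_i$ are pairwise transverse submersions and the abelian relations are defined. For a tangent vector $v$ we write $\ell_i(v)=v(u_i)$.

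Fix $p\in U$. For $m\geq1$, let $F^m(p)\subset\A(\W)$ consist of the relations such that the derivatives of orders $1,\ldots,m-1$ of every $f_i$ vanish at $u_i(p)$. Consider the subspaces of $\C^d$
\begin{align*}
R_m(p)&=\big\{\big(f_i^{(m)}(u_i(p))\big)_i\ :\ f\in F^m(p)\big\},\\
P_m(p)&=\big\{\big(Q(\ell_i)\big)_i\ :\ Q\text{ homogeneous of degree }m\text{ on }\mathrm{T}_p^*U\big\},
\end{align*}
and put $r_m=\dim R_m$. The $\ell_i$ being pairwise independent, $\dim P_m=\min(m+1,d)$. The term of degree $m$ of a relation in $F^m$ shows that $R_m$ is orthogonal to $P_m$. Hence
\begin{equation}\label{equa:bol}
r_m\leq\max(d-m-1,0),\qquad\rk\W=\sum_{m\geq1}r_m\leq\pi_d .
\end{equation}
If $\W$ has maximal rank, all these inequalities are equalities at every point of $U$.

\subsection{Nilpotent foliations and iterated integrals}\label{subsec:nilpotent}

For a field $K\supset\C$, we denote by $\Omega_K$ its space of \textsc{K\"ahler} differentials over $\C$. \emph{The symbol $\dd$ always denotes the differential of the algebraic \textsc{de Rham} complex}, even when the elements of $K$ are analytic functions. If $K$ is the function field of a variety, this is the usual differential of rational forms. Recall that elements of $K$ are algebraically independent if and only if their differentials are linearly independent over $K$. In particular, $K'\otimes_K\Omega_K\to\Omega_{K'}$ is injective for $K\subset K'$.

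\begin{defin}
A {\sl \textsc{Lie} system} is a $\C$-subspace $\fa\subset\Omega_K$, possibly of infinite dimension, such that $K\otimes_\C\fa\to\Omega_K$ is injective and $\dd\fa\subset\bigwedge^2_\C\fa$. The dual $\fa^*$ is then a \textsc{Lie} algebra, with bracket given by
\[
\eta([X,X'])=-\dd\eta(X,X'),\qquad\eta\in\fa .
\]
We say that $\fa$ has {\sl class $\leq c$} if all brackets of $c+1$ elements of $\fa^*$ vanish.
\end{defin}

The \textsc{Jacobi} identity is the equation $\dd^2=0$. The annihilator of a subsystem is an ideal of $\fa^*$. A finite sum of subsystems of class $\leq c$ has class $\leq c$, because its dual embeds in the product of their duals.

\begin{defin}
A {\sl nilpotent foliation of class $\leq c$} on a smooth irreducible algebraic variety is a foliation $\eta_1=\cdots=\eta_q=0$, where the $\eta_a$ are pointwise independent regular $1$-forms spanning a \textsc{Lie} system $\fa$ of class $\leq c$.
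\end{defin}

Let $(X_a)$ be the dual basis of $\fa^*$ and $\Theta=\sum\eta_aX_a$. In the enveloping algebra of $\fa^*$, modulo the $(c+1)$-st power of the augmentation ideal, consider \textsc{Chen}'s series \cite{Che77}
\[
I=1+\int\Theta+\int\Theta\,\Theta+\cdots .
\]
It is locally independent of the path, and its logarithmic derivative is $\Theta$. The leaves are therefore locally the level sets of $I$, whose coordinates are linear combinations of iterated integrals $\int\eta_{a_1}\cdots\eta_{a_m}$ with $m\leq c$.

\begin{defin}\label{defin:model}
Let $r=\rk\W$. A {\sl nilpotent model of class $\leq c$} of $\W$ at $p\in U$ consists of:
\begin{enumerate}
\item smooth affine varieties $Y_1,\ldots,Y_d$, with nilpotent foliations by curves $\G_i$ of class $\leq c$ and regular maps $\rho_i\colon Y_i\to\C^r$;
\item a smooth irreducible locally closed subvariety $Y\subset\prod Y_i$, with projections $\mathrm{pr}_i$, on which $\sum\rho_i\circ\mathrm{pr}_i=0$ and on which the pull-backs of the forms defining the $\G_i$ define a nilpotent foliation $\G$ by surfaces;
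\item a biholomorphism $G$ from $(U,p)$ onto a germ of leaf of $\G$, such that $\mathrm{pr}_i\circ G$ is a non-constant function of $u_i$ and the $r$ coordinates of $(\rho_i\circ\mathrm{pr}_i\circ G)_i$ form a basis of $\A(\W)$.
\end{enumerate}
\end{defin}

%=====================================================================

\section{Local study of webs of high rank}

\subsection{Semi-extremal webs}

We borrow the following term from \cite{PT13}.

\begin{defin}\label{defin:semi}
The web $\W$ is {\sl semi-extremal} if $r_1(p)=d-2$ and $r_2(p)=d-3$ at some point $p\in U$.
\end{defin}

Since $r_1$ and $r_1+r_2$ are ranks of holomorphic matrices, these equalities then hold on a dense open subset of $U$.

\begin{lem}\label{lem:threshold}
If $\rk\W\geq\pi_{d-1}+2$, then $\W$ is semi-extremal.
\end{lem}

\begin{proof}
We work near a generic point, where the $F^m$ are holomorphic subbundles of $\A(\W)\times U$. Let $p\mapsto f^p$ be a section of $F^{m+1}$, with leading vector $(c_i)\in R_{m+1}$. Differentiate the identities $(f^p_i)^{(l)}(u_i(p))=0$, $1\leq l\leq m$, along a vector $v$. We find that the derivative of $f^p$ along $v$ lies in $F^m$ and has leading vector $(-\ell_i(v)c_i)$. Thus
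\[
\operatorname{diag}\big(\ell_i(v)\big)\,R_{m+1}\subset R_m\qquad\text{for all }v .
\]
Choose a basis $v,v'$ with all $\ell_i(v)\neq0$. We get $r_{m+1}\leq r_m$. In case of equality, $R_{m+1}$ is stable under $\operatorname{diag}(\ell_i(v')/\ell_i(v))$, whose entries are distinct, so it is a sum of coordinate axes. No axis is orthogonal to $P_{m+1}$, hence $R_{m+1}=0$. Therefore $r_{m+1}\leq\max(r_m-1,0)$.

If $r_2\leq d-4$, this gives $\rk\W\leq(d-2)+\frac12(d-3)(d-4)=\pi_{d-1}+1$. So $r_2=d-3>0$, and then $r_1=d-2$.
\end{proof}

\subsection{The curves of a semi-extremal web}\label{subsec:curves}

From now on $\W$ is semi-extremal, and we choose a base point at which $r_1=d-2$ and $r_2=d-3$. By {\sl moving the base point} we mean replacing it by an arbitrarily close point outside a proper analytic subset, carrying along finitely many germs already constructed.

As in the method of \textsc{Poincar\'e} and \textsc{Blaschke} \cite{BB38}, we write a basis of $\A(\W)$ as a single vector equation
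\begin{equation}\label{equa:gamma}
\gamma_1(u_1)+\cdots+\gamma_d(u_d)=0,
\end{equation}
where the $\gamma_i$ are curves in $\C^r$. The space $R_1$ consists of all the linear relations between the $\ell_i$, so it contains a vector with no zero entry. We take a corresponding relation as the first element of the basis, and use its components as first integrals. Thus
\begin{equation}\label{equa:normal}
\text{the first coordinate of }\gamma_i(u_i)\text{ is }u_i .
\end{equation}

Let $L$ be the field of meromorphic germs at the base point. We use the coordinates $x=u_1$, $y=u_2$, and regard the $\ell_i$ as linear forms on $T=L\partial_x\oplus L\partial_y$. Let $v_i\in T$ span $\ker\ell_i$. A prime denotes the derivative of a function of $u_i$ with respect to $u_i$. Put
\[
z_i=\gamma_i'\in L^r,\qquad w_i=\gamma_i''\in L^r,\qquad E_m=\operatorname{span}_L\big\{\gamma_i^{(l)}:1\leq i\leq d,\ 1\leq l\leq m\big\},
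\]
with $E_0=0$. We define $P_m\subset L^d$ as before, using polynomials with coefficients in $L$. Then, for $m=1,2$ and $a\in L^d$,
\begin{equation}\label{equa:S}
\sum_ia_i\gamma_i^{(m)}\in E_{m-1}\quad\Longleftrightarrow\quad a\in P_m .
\end{equation}
Indeed, differentiating \eqref{equa:gamma} $m$ times gives the implication from right to left, so that $\dim E_m/E_{m-1}\leq d-m-1$. Evaluation at the base point gives $\dim E_m\geq r_1+\cdots+r_m$, which forces equality. If $\W$ has maximal rank, the same argument proves \eqref{equa:S} for $m=3$.

A nonzero element of $P_1$ has at most one zero entry. Hence any $d-2$ of the $z_i$ are linearly independent.

\begin{lem}\label{lem:key}
Let $a\in L^d$ and $1\leq j\leq d$. Assume that the first coordinate of $e=\sum_ia_iz_i$ vanishes and that $\sum_ia_i\ell_i(v_j)w_i\in E_1$. Then $e=0$.
\end{lem}

\begin{proof}
By \eqref{equa:S}, there is a quadratic form $Q$ with $a_i\ell_i(v_j)=Q(\ell_i)$ for all $i$. Taking $i=j$ gives $Q(\ell_j)=0$, so $Q(\ell)=\ell(v_j)\ell(v)$ for some $v\in T$. Thus $a_i=\ell_i(v)$ for $i\neq j$. Since $\sum\ell_i(v)z_i=0$, the vector $e$ is a multiple of $z_j$. The first coordinate of $z_j$ is $1$ by \eqref{equa:normal}, so $e=0$.
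\end{proof}

\begin{pro}\label{pro:fg}
The subfield of $L$ generated over $\C$ by the coordinates of all the $\gamma_i^{(m)}$, $m\geq0$, is finitely generated.
\end{pro}

\begin{proof}
Let $L_n$ be the field generated by the derivatives of order $m\leq n$. The equation $\sum\ell_iz_i=0$ shows that $\partial_xu_i$ and $\partial_yu_i$ lie in $L_1$. Hence $\partial_x$ and $\partial_y$ map $L_{n-1}$ into $L_n$. It suffices to prove that $L_n$ is algebraic over $L_{n-1}$ for $n=2d-2$: then $L_n$ is stable under $\partial_x,\partial_y$, and so contains all the derivatives.

Let $\xi$ be a derivation of $L$ vanishing on $L_{n-1}$, and put
\[
a_j=\xi\big(\gamma_j^{(n)}\big)/n!,\qquad b_j=\xi\big(\gamma_j^{(n+1)}\big)/(n+1)! .
\]
We must show that $a_j=0$. Let $\hat u_i\in L[[\varepsilon_1,\varepsilon_2]]$ be the \textsc{Taylor} series of $u_i(x+\varepsilon_1,y+\varepsilon_2)-u_i(x,y)$; its linear part is $\ell_i$. By \eqref{equa:gamma}, $\sum_{i,m}\gamma_i^{(m)}\hat u_i^m/m!=0$. Applying $\xi$ to the coefficients gives
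\begin{equation}\label{equa:variation}
\sum_j\big(a_j\hat u_j^{\,n}+b_j\hat u_j^{\,n+1}+\cdots\big)+\sum_i\big(z_i+w_i\hat u_i+\cdots\big)\,\xi(\hat u_i)=0 .
\end{equation}
We have $\xi(\hat u_1)=\xi(\hat u_2)=0$, and $z_3,\ldots,z_d$ are independent. So each $\xi(\hat u_i)$ has order $\geq n$; let $\varphi_i$ be its part of degree $n$.

The $d$ planes $\ell_j^n\cdot\langle\varepsilon_1,\varepsilon_2\rangle$ are in direct sum in the $2d$-dimensional space of binary forms of degree $2d-1$. Indeed, a form apolar to all of them has $d$ distinct double roots, and so is zero. In particular the $\ell_j^n$ are independent.

In degree $n$, equation \eqref{equa:variation} reads $\sum a_j\ell_j^n+\sum z_i\varphi_i=0$. Hence $a_j\in E_1$, and we can write
\[
a_j=-\sum_{i\geq3}a_{ij}z_i,\qquad\varphi_i=\sum_ja_{ij}\ell_j^n\quad(i\geq3).
\]
In degree $n+1$ and modulo $E_1$, it now reads
\[
\sum_j\ell_j^n\Big(b_j\ell_j+\sum_{i\geq3}a_{ij}\ell_iw_i\Big)\equiv0 .
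\]
Each bracket therefore vanishes modulo $E_1$. Evaluating the $j$-th one at $v_j$, we get $\sum_ia_{ij}\ell_i(v_j)w_i\in E_1$. The first coordinate of $a_j$ is zero by \eqref{equa:normal}, and Lemma~\ref{lem:key} gives $a_j=0$.
\end{proof}

%=====================================================================

\section{Nilpotent models of semi-extremal webs}

In this section we prove the main result.

\begin{thm}\label{thm:main}
Let $\W$ be a semi-extremal $d$-web, $d\geq4$. Then $\W$ has a nilpotent model of class $\leq d-2$ at every point of a dense open subset of $U$. This applies whenever $\rk\W\geq\pi_{d-1}+2$, and in particular to every web of maximal rank.
\end{thm}

We keep the notation of \S\ref{subsec:curves}. Each $v\in T$ is a derivation of $L$, so it acts on $\bigwedge^\bullet\Omega_L$ by contraction $\iota_v$ and by the \textsc{Lie} derivative $\LL_v=\iota_v\dd+\dd\iota_v$. Put
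\[
N=\{\eta\in\Omega_L:\iota_v\eta=0\text{ for all }v\in T\}.
\]
This is the space of \textsc{K\"ahler} differentials which vanish when read as analytic forms. On $N$, the operators $\LL_v=\iota_v\dd$ form a connection. We call $\eta\in N$ {\sl horizontal} if $\LL_v\eta=0$ for all $v$. Horizontal forms which are independent over $\C$ are independent over $L$: normalize one coefficient of a shortest relation to $1$, and differentiate.

For a function $h$ of $u_j$, put $\delta h=\dd h-h'\dd u_j\in N$. The map $\delta$ is a derivation, and a direct computation gives
\begin{equation}\label{equa:delta}
\LL_v\,\delta h=\ell_j(v)\,\delta h' .
\end{equation}
Put also $\tau_i=\dd u_i-(\partial_xu_i)\,\dd x-(\partial_yu_i)\,\dd y\in N$, so that $\tau_1=\tau_2=0$. Applying $\dd$ to \eqref{equa:gamma} and using $\sum\ell_iz_i=0$, we obtain the identity
\begin{equation}\label{equa:tau}
\sum_i\delta\gamma_i+\sum_iz_i\tau_i=0\qquad\text{in }N^r .
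\end{equation}

The proof of the theorem uses four lemmas.

\begin{lem}\label{lem:saturation}
After moving the base point, there are fields $K_j\subset L$ of functions of $u_j$, stable under differentiation and containing the coordinates of $\gamma_j$, such that the spaces $\fc_j$ of horizontal forms in $\Omega_{K_j}$ have the following properties:
\begin{enumerate}
\item $\delta K_j\subset K_j\fc_j$;
\item the $\fc_j$ and their sum $\fc$ are \textsc{Lie} systems;
\item $\fc_i\cap\fc_j=0$ for $i\neq j$.
\end{enumerate}
\end{lem}

\begin{proof}
Call a holomorphic germ in $u_j$ {\sl Noetherian} if it belongs to a finitely generated algebra of holomorphic germs in $u_j$ which is stable under differentiation. Noetherian germs form a ring; let $K_j$ be its field of fractions.

By Proposition~\ref{pro:fg}, the field generated by the coordinates of $\gamma_j$ and their derivatives is generated by a finite list $h=(h_1,\ldots,h_s)$ of them, in which we include the coordinates of $\gamma_j$. Let $D(h)$ be a common denominator of the $h'_a$. We move the base point so that $D(h)$ does not vanish there, for every $j$. The algebra $\C[h,1/D(h)]$ then shows that the coordinates of $\gamma_j$ are Noetherian.

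(1) Let $\C[h_1,\ldots,h_s]$ be any finitely generated algebra of holomorphic germs stable under differentiation, and write $h'=P(h)$ with $P$ polynomial. Then $\delta h'=J\,\delta h$, where $J$ is the Jacobian matrix of $P$ evaluated at $h$. Let $\Phi$ be an invertible holomorphic solution of $\Phi'=J\Phi$. Its entries are Noetherian, since $\C[h,\Phi]$ is stable under differentiation. By \eqref{equa:delta}, the entries of $\Phi^{-1}\delta h$ are horizontal. So $\delta h_a\in K_j\fc_j$, and (1) follows because $\delta$ is a derivation.

(2) By (1), $\Omega_{K_j}=K_j\dd u_j\oplus K_j\fc_j$. For $\eta\in\fc_j$, the form $\dd\eta$ is killed by every $\iota_v$, so it lies in $K_j\otimes\bigwedge^2\fc_j$. It is also killed by every $\LL_v$, so its coefficients are constant.

(3) Since $(u_i,u_j)$ is a coordinate system, $K_i$ and $K_j$ are linearly disjoint over $\C$. The union of a transcendence basis of each is then algebraically independent, whence $L\,\Omega_{K_i}\cap L\,\Omega_{K_j}=0$.
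\end{proof}

For each $j$, we set
\[
\fe_j=\fc_j\cap\sum_{i\neq j}\fc_i .
\]

\begin{lem}\label{lem:essential}
The coordinates of $\delta\gamma_j$ belong to $K_j\fe_j$.
\end{lem}

\begin{proof}
Let $N'=L\cdot\sum_{i\neq j}\fc_i$. This space is stable under the $\LL_v$ and contains the coordinates of $\delta\gamma_i$ for $i\neq j$. By \eqref{equa:tau},
\[
\delta\gamma_j+\sum_iz_i\tau_i\equiv0\pmod{N'} .
\]
Apply $\LL_{v_j}$, which kills $\delta\gamma_j$ by \eqref{equa:delta}:
\[
\sum_i\ell_i(v_j)w_i\tau_i+\sum_iz_i\LL_{v_j}\tau_i\equiv0\pmod{N'} .
\]
Let $\mu\colon N\to L$ be an $L$-linear form vanishing on $N'$, and put $a_i=-\mu(\tau_i)$. The two congruences give
\[
\mu(\delta\gamma_j)=\sum_ia_iz_i,\qquad\sum_ia_i\ell_i(v_j)w_i\in E_1 .
\]
The first coordinate of $\delta\gamma_j$ is $\delta u_j=0$, so $\mu(\delta\gamma_j)=0$ by Lemma~\ref{lem:key}. As $\mu$ is arbitrary, the coordinates of $\delta\gamma_j$ lie in $N'\cap K_j\fc_j$. This intersection is $K_j\fe_j$, because $L\otimes_\C\fc\to N$ is injective.
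\end{proof}

\begin{lem}\label{lem:goursat}
The space $\fe_j$ is a \textsc{Lie} system of class $\leq d-2$. Each finite subset of $\fe_j$ lies in a finite-dimensional subsystem.
\end{lem}

\begin{proof}
An intersection of two subsystems is a subsystem, since $\bigwedge^2V\cap\bigwedge^2V'=\bigwedge^2(V\cap V')$. Let $\fg=\fc^*$, let $\fg^m$ be the span of the brackets of $m$ elements, and let $\fk_i\subset\fg$ be the annihilator of $\fc_i$. Each $\fk_i$ is an ideal, and $\fk_i+\fk_j=\fg$ for $i\neq j$, because $\fc_i\cap\fc_j=0$.

Take $j=d$ to fix the notation. Given $X_1,\ldots,X_{d-1}\in\fg$, choose $X_i'\in\fk_i$ with $X_i\equiv X_i'$ modulo $\fk_d$. Then
\[
[X_1,[X_2,\ldots,X_{d-1}]]\equiv[X'_1,[X'_2,\ldots,X'_{d-1}]]\pmod{\fk_d},
\]
and the right-hand side lies in every $\fk_i$ with $i<d$. Hence
\[
\fg^{d-1}\subset\fk_d+\bigcap_{i<d}\fk_i .
\]
This space annihilates $\fe_d$, which therefore has class $\leq d-2$.

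For a finite-dimensional subspace $V\subset\fe_j$, let $V'$ be the span of the forms $\dd\eta(X,\cdot)$, with $\eta\in V$ and $X\in\fg$. It is a finite-dimensional subspace of $\fe_j$, and $\dd V\subset\bigwedge^2V'$. If $\fg^{m+1}$ annihilates $V$, then $\fg^m$ annihilates $V'$. So the sum $V+V'+V''+\cdots$ is finite, and it is a subsystem.
\end{proof}

\begin{lem}\label{lem:leaf}
Let $g$ be a non-constant holomorphic function of $u_j$, with values in a leaf of a nilpotent foliation by curves of class $\leq c$. Let $\mathcal O$ be the algebraic local ring at the image of the base point, and let $k\subset L$ be the field generated by the $\varphi\circ g$, $\varphi\in\mathcal O$. The defining forms of the foliation induce a \textsc{Lie} system $\fa\subset\Omega_k$ of horizontal forms, of class $\leq c$. For $\varphi,\psi\in k$ with $\psi$ non-constant,
\[
\varphi'/\psi'\in k\qquad\text{and}\qquad\dd\varphi-(\varphi'/\psi')\,\dd\psi\in k\fa .
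\]
\end{lem}

\begin{proof}
The homomorphism $\mathcal O\to k$ maps the defining forms $\eta_a$ to forms $\bar\eta_a\in\Omega_k$ satisfying the same structure equations. They lie in $N$, because $g$ is tangent to the foliation. The structure equations then give $\iota_v\dd\bar\eta_a=0$, so they are horizontal. Their span $\fa$ is thus a \textsc{Lie} system, and its dual is a subalgebra of the \textsc{Lie} algebra of the foliation.

Let $\theta$ be a vector field with coefficients in $\mathcal O$ generating the foliation. For $\varphi,\psi\in\mathcal O$, the form $\theta(\psi)\dd\varphi-\theta(\varphi)\dd\psi$ belongs to $\sum\mathcal O\eta_a$. Moreover $\varphi'/\psi'=\theta(\varphi)/\theta(\psi)$ along $g$, if $\psi\circ g$ is non-constant. This proves the last assertion for the images of elements of $\mathcal O$. It extends to $k$ by the quotient rule and the chain rule.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
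The existence of a model is an open condition on the point. So it suffices to construct one after moving the base point.

\smallskip
\textbf{\textit{1.}} \emph{The varieties $Y_j$.} Fix $j$. By Lemmas~\ref{lem:essential} and~\ref{lem:goursat}, there are independent forms $\eta_1,\ldots,\eta_q\in\fe_j$, spanning a \textsc{Lie} system of class $\leq d-2$, such that
\begin{equation}\label{equa:dgamma}
\dd\gamma_j=z_j\,\dd u_j+\sum_ah_a\eta_a,\qquad h_a\in K_j^r .
\end{equation}
All the terms of this identity are defined over a finitely generated subfield of $K_j$. Choose a smooth affine model $Y'$ of this subfield, on which they are regular and on which $\eta_1,\ldots,\eta_q,\dd u_j$ are pointwise independent. The coordinate functions of $Y'$ are meromorphic functions of $u_j$. After moving the base point, they define a holomorphic curve $g(u_j)$ in $Y'$. It is tangent to the foliation $\eta_1=\cdots=\eta_q=0$, since the $\eta_a$ lie in $N$. Let $y_0\in Y'$ be the image of the base point, and let $\Sigma$ be the germ of leaf through $y_0$.

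Cutting $Y'$ by a general affine subspace through $y_0$ and shrinking, we obtain a smooth irreducible subvariety $Y''\ni y_0$ of dimension $q+1$ on which $\eta_1,\ldots,\eta_q,\dd u_j$ is a coframe. On $Y''$ the $\eta_a$ define a nilpotent foliation by curves. Let $g_j(u_j)$ be its leaf through $y_0$, parametrized by the regular function $u_j$.

Both curves $g$ and $g_j$ lie in $\Sigma$. By \eqref{equa:dgamma}, the restriction to $\Sigma$ of the regular map $\gamma_j$ depends only on $u_j$. It therefore takes the same values along $g_j$ as along $g$. Apply Lemma~\ref{lem:leaf} to $g_j$. We obtain a finitely generated field $k_j$ of functions of $u_j$, stable under differentiation and containing the coordinates of $\gamma_j$, and a finite-dimensional \textsc{Lie} system $\fa_j$ of horizontal forms, of class $\leq d-2$, such that
\begin{equation}\label{equa:kj}
\delta k_j\subset k_j\fa_j,\qquad\Omega_{k_j}=k_j\,\dd u_j\oplus k_j\fa_j .
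\end{equation}
Let $Y_j$ be a smooth affine model of $k_j$ on which $\rho_j:=\gamma_j$ is regular, and on which $\dd u_j$ and a basis of $\fa_j$ form a coframe. Then $\fa_j$ defines a nilpotent foliation by curves $\G_j$ on $Y_j$.

\smallskip
\textbf{\textit{2.}} \emph{The variety $Y$.} Let $k\subset L$ be the compositum of the $k_j$, and $\fa=\sum\fa_j$. This is a \textsc{Lie} system of horizontal forms, of class $\leq d-2$. The field $k$ contains the coordinates of the $z_i$, hence the partial derivatives of the $u_i$. Since $z_3,\ldots,z_d$ are independent, \eqref{equa:tau} and \eqref{equa:kj} give $\tau_i\in k\fa$ for all $i$. Consequently
\begin{equation}\label{equa:k}
\Omega_k=k\,\dd x\oplus k\,\dd y\oplus k\fa .
\end{equation}
The inclusions $k_j\subset L$ define a meromorphic map $G$ with values in $\prod Y_j$, whose $j$-th component is a non-constant function of $u_j$. The \textsc{Zariski} closure of its image has function field $k$. Let $Y$ be a smooth dense open subset of this closure on which $\dd x,\dd y$ and a basis of $\fa$ form a coframe; it exists by \eqref{equa:k}. Then $\fa$ defines a nilpotent foliation by surfaces $\G$ on $Y$, and $\sum\rho_j\circ\mathrm{pr}_j=0$ on $Y$ by \eqref{equa:gamma}.

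After moving the base point, $G$ is holomorphic with values in $Y$. It is an immersion, since $x$ and $y$ are regular functions on $Y$. It is tangent to $\G$, since $\fa\subset N$. So it parametrizes a germ of leaf, and all the conditions of Definition~\ref{defin:model} hold. The last assertion of the theorem follows from Lemma~\ref{lem:threshold}.
\end{proof}

The existence of a nilpotent model has the following concrete consequence.

\begin{cor}\label{cor:linear}
Assume that $\W$ has a nilpotent model of class $\leq c$ at some point; for a semi-extremal web one can take $c=d-2$. Let $t$ and $h(t)$ be the $j$-th components of two abelian relations, with $t$ non-constant. If $h\neq0$ satisfies a homogeneous linear differential equation over $\C(t)$, then the differential \textsc{Galois} group $H$ of its minimal equation has a nilpotent \textsc{Lie} algebra $\mathfrak h$, of class $\leq c$.
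\end{cor}

\begin{proof}
We choose the base point so that $t$ is a submersion and the equation is regular. Apply Lemma~\ref{lem:leaf} to $\mathrm{pr}_j\circ G$. The resulting field $k$ contains $t$, $h$ and the derivatives of $h$ with respect to $t$. Write the minimal equation as a companion system with matrix $A(t)$, and let $\Phi$ be a fundamental solution. The solution vector defined by $h$ is $\mathbf h=\Phi e$, with $e$ constant.

The matrix $\Theta=\Phi^{-1}(\dd\Phi-A\Phi\,\dd t)$ has entries in $N$ and satisfies $\dd\Theta=-\Theta\wedge\Theta$. Its entries are therefore horizontal. Together with $\fa$ they span a \textsc{Lie} system $\mathfrak b$, and $X\mapsto X(\Theta)$ is a homomorphism from $\mathfrak b^*$ to matrices. Its image is $\mathfrak h$. Indeed, by \textsc{Picard}--\textsc{Vessiot} theory, $\Phi$ is the generic point of an $H$-torsor over $\C(t)$. Modulo $\dd t$, the matrix $\Theta$ is the \textsc{Maurer}--\textsc{Cartan} form of this torsor, and reduction modulo $\dd t$ is injective on $N$.

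By Lemma~\ref{lem:leaf}, the entries of $\Theta e=\Phi^{-1}(\dd\mathbf h-A\mathbf h\,\dd t)$ lie in $L\fa$. Being horizontal, they lie in $\fa$. Hence all brackets of $c+1$ elements of $\mathfrak h$ annihilate $e$. The span of these brackets is stable under conjugation by $H$, and the orbit $He$ spans the solution space by minimality. So these brackets vanish.
\end{proof}

Thus $h$ cannot be the \textsc{Airy} function, for which $H=\mathrm{SL}_2(\C)$, nor the error function, for which $H$ is the affine group of the line.

%=====================================================================

\section{Examples}

We first describe the models of the classical webs. We then show that neither the bound on the rank nor the use of transcendental leaves can be dispensed with in Theorem~\ref{thm:main}.

\begin{eg}
Let $C$ be an irreducible plane curve of degree $d$, let $\omega_1,\ldots,\omega_r$ be a basis of its abelian differentials, and let $C^\circ\subset C$ be a smooth affine open subset. Take $Y_i=C^\circ\times\C^r$, with coordinates $l_a$ on $\C^r$ and closed forms $\dd l_a-\omega_a$. Let $Y$ be the set of $d$-tuples lying over the transverse line sections of $C$ and whose $\C^r$-components have sum zero. By \textsc{Abel}'s theorem, this is a model of class $1$ of the web dual to $C$.

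For \textsc{Bol}'s web, take $Y_i=(\C\smallsetminus\{0,1\})\times\C^3$, with coordinates $(t,l_0,l_1,l_2)$. Put $\omega_0=\dd t/t$, $\omega_1=\dd t/(t-1)$ and
\[
\eta_0=\dd l_0-\omega_0,\qquad\eta_1=\dd l_1-\omega_1,\qquad\eta_2=\dd l_2+l_0(\eta_1-\omega_1)-l_1(\eta_0-\omega_0).
\]
The forms $\eta_0,\eta_1$ are closed and $\dd\eta_2=2\eta_0\wedge\eta_1$, so the class is $2$. On a suitable leaf, $l_0=\log t$, $l_1=\log(1-t)$, and $l_2$ is a multiple of the \textsc{Rogers} dilogarithm. The six abelian relations are linear in these functions.
\end{eg}

\begin{eg}\label{eg:sharp}
Let $\lambda_1,\ldots,\lambda_{d-3}$ be distinct nonzero constants. Near a generic point, consider the $d$-web
\[
\W=\W\big(x,\ y,\ x+\lambda_1y,\ \ldots,\ x+\lambda_{d-3}\,y,\ y+h(x)\big),
\]
where $h$ is any non-affine holomorphic function. The first $d-1$ foliations form a parallel web, of rank $\pi_{d-1}$, and the definition of $u_d$ is one more relation. So $\rk\W\geq\pi_{d-1}+1$, and both $x$ and $h(x)$ are first components of abelian relations.

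If $h$ is the \textsc{Airy} function, Corollary~\ref{cor:linear} shows that $\W$ has no nilpotent model of any class. The bound $\pi_{d-1}+2$ is therefore sharp for every $d\geq4$.
\end{eg}

\begin{eg}\label{eg:transcendental}
For $\lambda\in\C\smallsetminus\mathbb Q$, consider near a generic point the $6$-web
\[
\W=\W\big(x,\ y,\ x+y,\ x-y,\ e^x+e^y,\ e^{\lambda x}+e^{\lambda y}\big).
\]
The first four foliations carry three abelian relations. The function $u=e^x+e^y$ enters three more:
\[
u=e^x+e^y,\qquad u^2=e^{2x}+e^{2y}+2e^{x+y},\qquad\log u=y+\log(1+e^{x-y}).
\]
The last function likewise enters three. So $\rk\W\geq9=\pi_6-1$, and Theorem~\ref{thm:main} applies.

The functions $e^{x-y}$ and $e^{\lambda(x-y)}$ are cross-ratios of tangent directions of $\W$. They are functionally dependent and algebraically independent, which is impossible for two algebraic functions on a surface. Hence $\W$ is not equivalent to a subweb of any global web on a projective surface.
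\end{eg}

%=====================================================================

\section{Applications to the algebraicity of webs of maximal rank}

We now give a condition under which ordinary abelian integrals on curves suffice. It is satisfied by the webs dual to irreducible plane curves.

\begin{thm}\label{thm:algebraic}
Let $\W$ be a $d$-web of maximal rank, $d\geq5$, one of whose $(d-1)$-subwebs has rank zero. There exist a projective surface $M$, projective curves $Z_i$ and dominant rational maps $M\dashrightarrow Z_i$ such that, near a generic point, $\W$ is equivalent to the web formed by the fibres of these maps. The $i$-th component of every abelian relation is the integral of a rational $1$-form on $Z_i$.
\end{thm}

We use the objects $k_i$, $\fa_i$, $\fa$, $Y_i$, $Y$ and $G$ constructed in the proof of Theorem~\ref{thm:main}. By construction, the curve $\mathrm{pr}_i\circ G$ is \textsc{Zariski} dense in $Y_i$.

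We need two classical facts. On a smooth affine variety, a closed regular $1$-form with zero cohomology class is the differential of a regular function \cite{Gro66}. A smooth variety $V$ has a morphism to a semi-abelian variety $\mathrm{Alb}(V)$, functorial up to translations, which induces an isomorphism on $H^1(\,\cdot\,,\C)$ and whose image generates $\mathrm{Alb}(V)$ by its differences \cite{Iit76}.

\begin{lem}\label{lem:albanese}
Let $I\subset\{1,\ldots,d\}$. If the sum $\sum_{i\in I}\fa_i$ is not direct, then the subweb $\W(u_i:i\in I)$ has a nonzero abelian relation at the base point.
\end{lem}

\begin{proof}
Let $\sum_{i\in I}\eta_i=0$, with $\eta_i\in\fa_i$ not all zero. If some $\eta_i$ is not closed, the forms $\dd\eta_i(X,\cdot)$ give another nontrivial relation for a suitable $X\in\fa^*$. As $\fa^*$ is nilpotent, this process stops. So we may assume that all the $\eta_i$ are closed.

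A nonzero $\eta_i$ has a nonzero class in $H^1(Y_i,\C)$. Otherwise $\eta_i=\dd h$ with $h\in k_i$, and $\eta_i\in N$ would force $h$ to be constant. Hence the map $\bigoplus_{i\in I}H^1(Y_i,\C)\to H^1(Y,\C)$ is not injective. It follows that the homomorphism $\mathrm{Alb}(Y)\to\prod_{i\in I}\mathrm{Alb}(Y_i)$ has a nonzero cokernel $B$.

The induced maps $\beta_i\colon Y_i\to B$ are not all constant, and $\sum\beta_i\circ\mathrm{pr}_i$ is constant on $Y$. By \textsc{Zariski} density, some $\beta_i\circ\mathrm{pr}_i\circ G$ is non-constant. Lift these maps to the universal cover of $B$, which is a vector space, and apply a suitable linear form. This gives the required relation.
\end{proof}

We extend each $X\in\fa^*$ to an $L$-linear form on $L\fa$. By \eqref{equa:kj}, $X(\delta\gamma_i)$ is then a function of $u_i$, and its first coordinate is zero. For a vector $e$, we denote by $e^1$ its first coordinate.

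\begin{lem}\label{lem:translation}
Assume that $\W$ has maximal rank and $d\geq5$. Let $i\neq j$, and let $X\in\fa^*$ vanish on $\fa_l$ for all $l\neq i,j$. There is a constant vector $e\in\C^r$ such that
\[
X(\delta\gamma_i)=e-e^1z_i,\qquad X(\delta\gamma_j)=-e+e^1z_j .
\]
\end{lem}

\begin{proof}
Put $\sigma=X(\delta\gamma_i)+X(\delta\gamma_j)$. By \eqref{equa:tau}, $\sigma=\sum_la_lz_l$ for some $a\in L^d$. Let $\partial_i,\partial_j$ be the partial derivatives in the coordinates $(u_i,u_j)$. Then $\partial_i\partial_j\sigma=0$, and so
\[
\sum_la_l\,\ell_l(\partial_i)\,\ell_l(\partial_j)\,\gamma_l'''\in E_2 .
\]
By \eqref{equa:S} for $m=3$, we have $a_l\ell_l(\partial_i)\ell_l(\partial_j)=Q(\ell_l)$ for a cubic form $Q$. This form vanishes at $\ell_i$ and $\ell_j$, so $Q(\ell)=\ell(\partial_i)\ell(\partial_j)\ell(v)$ for some $v\in T$. Thus $a_l=\ell_l(v)$ for $l\neq i,j$, and $\sigma\in Lz_i+Lz_j$. Since $\sigma^1=0$, we get $\sigma=a(z_i-z_j)$ with $a\in L$.

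Applying $\partial_i\partial_j$ again gives $(\partial_ja)w_i-(\partial_ia)w_j\in E_1$. An element of $P_2$ with $d-2\geq3$ zero entries is zero, so $a$ is constant by \eqref{equa:S}. The vector
\[
e=X(\delta\gamma_i)-az_i=-X(\delta\gamma_j)-az_j
\]
is a function of $u_i$ and also a function of $u_j$, hence is constant. Finally $e^1=-a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:algebraic}]
Say that $\W(u_1,\ldots,u_{d-1})$ has rank zero. Since $\W$ has maximal rank, \eqref{equa:bol} shows that every abelian relation at the base point comes from $\A(\W)$. So this subweb has rank zero at the base point too, and by Lemma~\ref{lem:albanese} the sum $\fa_1+\cdots+\fa_{d-1}$ is direct.

It follows that $\fa^*$ has a basis each of whose elements satisfies the hypothesis of Lemma~\ref{lem:translation} for some pair $(i,d)$. Expanding in the dual basis, we obtain vectors of horizontal forms $\theta_i\in\C^r\otimes\fa$ such that
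\[
\delta\gamma_i=\theta_i-z_i\theta_i^1,\qquad\sum_i\theta_i=0 .
\]
By \eqref{equa:delta}, $\delta z_i=-w_i\theta_i^1$ and $\delta w_i=-\gamma_i'''\theta_i^1$. With $\omega_i=\dd u_i-\theta_i^1$, these identities become
\begin{equation}\label{equa:omega}
\dd\gamma_i=\theta_i+z_i\omega_i,\qquad\dd z_i=w_i\omega_i,\qquad\dd w_i=\gamma_i'''\omega_i .
\end{equation}

Let $\kappa_i\subset L$ be the field generated by the coordinates of $z_i$ and $w_i$. By \eqref{equa:omega}, its transcendence degree is at most one. It equals one, because $w_i\neq0$ by \eqref{equa:S}. So $\kappa_i$ is the function field of a projective curve $Z_i$. Choose a coordinate $t$ of $z_i$ with $t'\neq0$. The derivative of $\gamma_i$ with respect to $t$ is $z_i/t'$, which has coordinates in $\kappa_i$. Thus the coordinates of $\gamma_i$ are integrals of rational $1$-forms on $Z_i$.

Summing the first identity of \eqref{equa:omega} over $i$ gives $\sum z_i\omega_i=0$. Hence every $\omega_i$ lies in $L\omega_1+L\omega_2$, and the compositum of the $\kappa_i$ has transcendence degree two. It is the function field of a projective surface $M$. The resulting meromorphic map to $M$ has generic rank two, since $\kappa_1$ and $\kappa_2$ contain non-constant functions of $x$ and of $y$ respectively. This map carries $\W$ to the web formed by the fibres of the maps $M\dashrightarrow Z_i$.
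\end{proof}

%=====================================================================

\end{document}
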